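\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vrad}{\operatorname{vrad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sph}{S^{n-1}}

\begin{document}
\title{Volumes of Nonnegative Polynomials Certified by Hyperbolic Relaxations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed degree $2k$, compact bases of the cones of sums of squares and of nonnegative forms in $n$ variables have volume radii of order $n^{-k/2}$ and $n^{-1/2}$. We prove that no semidefinite or hyperbolic programming relaxation of moderate size closes this gap. The forms certified by a relaxation built on a hyperbolic polynomial of degree $m$, in any number of variables, have volume radius $O(n^{-k/2}(\log mn)^{(k+1)/2})$. Thus sums of squares have the optimal exponent among all hyperbolic relaxations of degree $\exp(n^{o(1)})$. The bound comes from a general theorem on projected sections of hyperbolicity cones, which also applies to random tensors and to separable quantum states.
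\end{abstract}
\maketitle

\section{Introduction}

Write $P_{n,2k}$ for the space of real forms of degree $2k$ in $n\ge2$ variables. It contains the cone $C$ of nonnegative forms and the smaller cone $Sq$ of sums of squares. Blekherman \cite{Bl} showed that for fixed $k$ the natural bases of these cones have volume radii of order
\[
n^{-1/2}\qquad\text{and}\qquad n^{-k/2}
\]
respectively. So in degree four and higher, sums of squares account for a vanishing part of the nonnegative forms.

The computational interest of $Sq$ is that it is described by a semidefinite program of size polynomial in $n$. It is therefore natural to ask whether the loss in volume is a defect of this particular program, or whether every convex program of comparable size suffers it. See \cite{BV} for the general problem of approximating convex bodies by tractable ones.

We study this question for hyperbolic programming \cite{Gu}, where the determinant is replaced by an arbitrary hyperbolic polynomial. This class contains linear, second order cone and semidefinite programming. The degree of the polynomial plays the role of the matrix size, and it governs the number of iterations of interior point methods. A hyperbolicity cone can require exponentially large matrices to be written as a section of a semidefinite cone \cite{RRSW}. According to the recent preprint \cite{OA}, some hyperbolicity cones are not even projections of such sections. Hence bounds for semidefinite programs do not carry over to hyperbolic ones.

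We show that the exponent $k/2$ is nevertheless optimal among all hyperbolic relaxations of degree $\exp(n^{o(1)})$. The result is unconditional. We assume no symmetry, no bound on the number of auxiliary variables, and no bound on the cost of evaluating the hyperbolic polynomial.

Let us place this among earlier results. Lower bounds for the sum of squares hierarchy on random forms appear in \cite{BGL,HKP}. Lower bounds for linear programs on random inputs appear in \cite{Fa,BR,Gh}. For general semidefinite programs, Lee, Raghavendra and Steurer \cite{LRS} proved superpolynomial bounds on worst-case instances. Kothari and Lin \cite{KL} made these nearly exponential, and separable states are treated in \cite{GHR}. The arguments of \cite{LRS,KL} take square roots of positive semidefinite matrices, an operation that a general hyperbolicity cone lacks. For hyperbolicity cones, Saunderson \cite{Sa1} found obstructions to exact representations in terms of chains of faces. These do not address approximation.

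\section{Main Theorems}

We use the notation of \cite{Bl}. Let $\sigma$ be the uniform probability measure on $\sph$, and give $P_{n,2k}$ the inner product of $L^2(\sigma)$. Let $M$ be the hyperplane of forms of integral zero, $D_M$ its dimension, and $r^{2k}=(x_1^2+\dots+x_n^2)^k$. The bases of the two cones are
\[
\widetilde C=\{f\in M\mid f+r^{2k}\in C\},\qquad
\widetilde{Sq}=\{f\in M\mid f+r^{2k}\in Sq\}.
\]
For a convex set $K$ in a Euclidean space of dimension $D$ with unit ball $B$, we write $K^\circ$ for the polar and
\[
\vrad K=(\operatorname{Vol}K/\operatorname{Vol}B)^{1/D}.
\]

A form $h$ of degree $m\ge1$ on a finite-dimensional real vector space $E$ is \emph{hyperbolic} with respect to $e\in E$ if $h(e)\ne0$ and, for every $u\in E$, all roots of $z\mapsto h(ze-u)$ are real. The points $u$ for which all roots are nonnegative form the \emph{hyperbolicity cone} $\Lambda$. A \emph{hyperbolic shadow of degree $m$} is a set
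\[
\pi(\Lambda\cap\mathcal A),
\]
where $\mathcal A\subseteq E$ is an affine subspace and $\pi$ is an affine map. When $h$ is the determinant of symmetric $m\times m$ matrices, this set is called a \emph{spectrahedral shadow of size $m$}.

For $v\in\sph$ let $q_v\in M$ represent evaluation at $v$, so that $\ip f{q_v}=f(v)$ for $f\in M$. A \emph{hyperbolic relaxation} is a hyperbolic shadow $R\subseteq M$ containing every $q_v$. Minimizing $\ip fy$ over $y\in R$ is a hyperbolic program, and its value is a lower bound for $f$ on the sphere. The part of $\widetilde C$ that it certifies is
\[
\widetilde K(R)=\{f\in M\mid \ip fy\ge-1\text{ for all }y\in R\}.
\]
The usual moment relaxation has degree $\binom{n+k-1}{k}$ and certifies $\widetilde{Sq}$.

\begin{theorem}\label{main}
There is a constant $\alpha_1$, depending only on $k$, such that every hyperbolic relaxation $R$ of degree $m$ satisfies
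\[
\vrad\widetilde K(R)\le\alpha_1\,n^{-k/2}(\log mn)^{(k+1)/2}.
\]
The same bound holds for every spectrahedral shadow of size $m$ contained in $\widetilde C$.
\end{theorem}

In particular, improving on sums of squares by a factor $n^\epsilon$ requires degree $\exp(\Omega(n^{2\epsilon/(k+1)}))$. For $k\ge2$, reaching a constant fraction of $\vrad\widetilde C$ requires degree $\exp(\Omega(n^{(k-1)/(k+1)}))$.

The next theorem shows that the dependence on $m$ is correct up to one factor of $\log m$ and a power of $\log n$. It is a volume version of known spectral certificates \cite{BGL,WEM}, and we include it for comparison.

\begin{theorem}\label{converse}
There is a constant $\beta_1>0$, depending only on $k$, with the following property. For $k\le\ell\le n$, the body $\widetilde C$ contains a spectrahedral shadow $K_\ell$ of size $m=\binom{n+\ell-1}{\ell}$ with
\[
\vrad K_\ell\ge\beta_1\,n^{-k/2}\,\ell^{k/2}(\log m)^{-1/2}.
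\]
\end{theorem}

The proof of Theorem \ref{main} uses little about the vectors $q_v$ beyond their being nearly orthogonal. Here is the general statement.

\begin{theorem}\label{general}
There are absolute constants $\alpha,\beta>0$ with the following property. Let $x$ be a random unit vector in $\R^D$ with support $X$, such that $\E x=0$ and $\E xx^T=I/D$. Let $Q\supseteq X$ be a hyperbolic shadow of degree $m$. For an integer $p\ge\alpha\log(2mD)$ put
\[
\theta=\max_{y\in X}\big(\E\ip xy^{4p}\big)^{1/(4p)},\qquad w=(p\theta)^{-1/2}.
\]
Then
\[
\vrad Q^\circ\le\frac{\alpha\sqrt D}{w},\qquad \vrad Q\ge\frac{\beta w}{\sqrt D}.
\]
Moreover, a standard Gaussian vector $g$ satisfies $\sup_{y\in Q}\ip gy\ge\beta w$ with probability at least $1-2\exp(-\beta D)$.
\end{theorem}

Two limits of these results should be stated. As usual for extended formulations, the feasible set is fixed and the input enters only through the objective. Also, the hyperbolic shadow in Theorem \ref{main} is $R$, and $\widetilde K(R)$ is its polar up to sign. We do not prove the bound for hyperbolic shadows that are themselves contained in $\widetilde C$, such as those arising from the certificates of \cite{Sa2}. For semidefinite programs duality removes this distinction.

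Section 3 gathers the standard facts that we need, and Section 4 explains the argument informally. Section 5 contains the main step, a positivity theorem valid in every hyperbolicity cone. We deduce Theorem \ref{general} in Section 6, and Theorems \ref{main} and \ref{converse} in Section 7. Section 8 treats tensors and separable states.

\section{Preliminaries}

\subsection{Hyperbolic Polynomials}
Let $h$ be hyperbolic of degree $m$ with respect to $e$. The roots $\lambda_1(u)\le\dots\le\lambda_m(u)$ of $h(ze-u)$ are the \emph{eigenvalues} of $u$. We write $u\succeq v$ if $u-v\in\Lambda$. The following facts are due to G\aa rding \cite{Ga}; see also \cite{BGLS}.
\begin{itemize}
\item $\Lambda$ is a closed convex cone with interior $\{\lambda_1>0\}$.
\item $h$ is hyperbolic with respect to every interior point of $\Lambda$, and the resulting cone is again $\Lambda$.
\item If $u\succeq v$, then $\lambda_i(u)\ge\lambda_i(v)$ for all $i$.
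\end{itemize}

By Newton's identities, $|u|^2=\sum_i\lambda_i(u)^2$ is a positive semidefinite quadratic form on $E$. We define the \emph{defect} of $u$ by
\begin{equation}\label{defect}
\delta(u)=\inf\{s\ge0\mid u+se\succeq0\}.
\end{equation}
It is convex, and $\delta(u)=\max(0,-\lambda_1(u))\le|u|$. Each interior point $u$ of $\Lambda$ gives a seminorm
\[
\|v\|_u=\min\{s\ge0\mid -su\preceq v\preceq su\}.
\]
We have $\|v\|_e\le|v|$. If $u\succeq ae$ with $a>0$, then $\|v\|_u\le\|v\|_e/a$.

Fix an integer $p\ge1$ and put
\[
\Phi(u)=\sum_i\lambda_i(u)^{-p},\qquad G(u;v)=-\frac1p\,\partial_v\Phi(u).
\]
The reciprocals of the eigenvalues are the roots of $h(e-zu)$. So $\Phi$ is a polynomial divided by $h^p$, and $G$ is a polynomial divided by $h^{p+1}$. Both extend to complex $u$ with $h(u)\neq0$.

\begin{lemma}\label{gradient}
If $u$ is an interior point of $\Lambda$, then $G(u;v)\ge0$ for all $v\in\Lambda$, and
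\[
G(u;u)=\sum_i\lambda_i(u)^{-p},\qquad G(u;e)=\sum_i\lambda_i(u)^{-p-1}.
\]
If $u$ is complex and $\operatorname{Re}u\succeq ae$ with $a>0$, then $h(u)\ne0$ and
\[
|G(u;v)|\le m\,(2/a)^{p+1}\|v\|_e\qquad\text{for all }v\in E.
\]
\end{lemma}

\begin{proof}
The first three claims follow from monotonicity of the eigenvalues, from homogeneity, and from $\lambda_i(u+se)=\lambda_i(u)+s$.

If $u_1$ is interior and $u_2$ is real, then $h(u_1+iu_2)=i^mh(u_2-iu_1)\ne0$, since $h$ is hyperbolic with respect to $u_1$. Applying this to $u-ze$, we see that $\operatorname{Re}u\succeq ae$ forces all roots of $h(ze-u)$ to have real part at least $a$. It follows that $|\Phi(u+zv)|\le m(2/a)^p$ whenever $|z|\,\|v\|_e\le a/2$. Cauchy's estimate gives the bound.
\end{proof}

The next lemma replaces the usual rescaling of semidefinite factorizations \cite{BDP}.

\begin{lemma}\label{center}
Any points $b_1,\dots,b_N\in\Lambda$ have a convex combination $\bar b$ such that $b_j\preceq m\bar b$ for all $j$.
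\end{lemma}

\begin{proof}
Suppose first that all $b_j$ are interior, and let $\bar b$ maximize $|h|$ on their convex hull. Then
\[
\partial_{b_j}\log|h|(\bar b)\le\partial_{\bar b}\log|h|(\bar b)=m.
\]
The left side is the sum of the eigenvalues of $b_j$ with respect to $\bar b$. They are nonnegative, so each is at most $m$. In general, apply this to the points $b_j+\eta e$ and take a limit point as $\eta\downarrow0$.
\end{proof}

\subsection{Gaussian Space}
We refer to \cite{Ja} for this material. Let $g$ be a standard Gaussian vector in $\R^D$, and let $\|\cdot\|_p$ denote the $L^p$ norm of a random variable. The monic Hermite polynomials satisfy $H_j'=jH_{j-1}$. For unit vectors $x,y$,
\begin{align}
\E\,H_i(\ip gx)H_j(\ip gy)&=\mathbf 1_{i=j}\;j!\,\ip xy^j,\label{orth}\\
\E\,\phi(g)H_j(\ip gy)&=\E\,\partial_y^j\phi(g).\label{parts}
\end{align}
In \eqref{parts}, $\phi$ is smooth, and it and its derivatives have polynomial growth.

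For $0\le\rho<1$ let $T_\rho\phi(g)=\E_\xi\,\phi(\rho g+\sqrt{1-\rho^2}\,\xi)$, where $\xi$ is an independent copy of $g$. This operator contracts every $L^p$ norm and multiplies $H_j(\ip gx)$ by $\rho^j$. If $\phi$ is continuous with polynomial growth, then $T_\rho\phi$ is smooth. Bessel's inequality for the Hermite expansion in $\xi$ bounds the Hilbert--Schmidt norm of its derivatives pointwise:
\begin{equation}\label{smooth}
|\nabla^iT_\rho\phi|\le(1-\rho^2)^{-i/2}\sqrt{i!}\,(T_\rho\phi^2)^{1/2}.
\end{equation}

By hypercontractivity, a polynomial $\phi$ of degree $j$ satisfies
\begin{equation}\label{hyper}
\|\phi\|_p\le p^{j/2}\|\phi\|_2\qquad(p\ge2).
\end{equation}
Minkowski's inequality extends this to polynomials with values in a Euclidean space. It also holds for a multihomogeneous form of total degree $j$ on a product of unit spheres. Indeed, at Gaussian vectors such a form acquires an independent radial factor, whose $L^p$ norm is at least its $L^2$ norm.

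\subsection{Three Inequalities from Convexity}
Below, $c$ denotes a positive absolute constant that may change from line to line.

Sudakov's inequality \cite{LT} states that if $\E\sup_{f\in S}\ip fg\le b$, then an $a$-separated subset of $S$ has at most $\exp(cb^2/a^2)$ points. Gaussian concentration \cite{LT} states that an $L$-Lipschitz function of $g$ falls more than $a$ below its median with probability at most $\exp(-a^2/(2L^2))$. The Bourgain--Milman inequality \cite{BM} states that $\vrad K\cdot\vrad K^\circ\ge c$ for every convex body $K$ with the origin in its interior.

\section{Outline of Proofs}

To prove Theorem \ref{general} we look for a point of $Q$ far out in a random direction $g$. Lift each $x\in X$ to a point $b(x)\in\Lambda\cap\mathcal A$. Any normalized signed average of the points $b(x)$ stays in $\mathcal A$, so the difficulty is to stay in $\Lambda$.

As weights we take the series $\exp(t\ip gx-t^2/2)$, truncated at a degree of order $\log(mD)$. This is the pseudo-calibration of \cite{BHK,HKP}. The $L^2$ norms of its terms are controlled by the moments of $\ip xy$, as in the low-degree method \cite{KWB}. For $t$ of order $w$, the resulting average $W(g)$ projects close to $tg/D$. We must show that $W(g)$ has a very small defect.

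Add to $W$ a multiple $\tau(g)e$ large enough that $U=W+\tau e$ is inside the cone. The functional $G(U;\cdot)$ is nonnegative on $\Lambda$, and for large $p$ it detects the smallest eigenvalue of $U$. (Derivatives of $h$ are used to produce such functionals in \cite{KPV,Sa2}.) If the defect of $W$ were a substantial part of $\tau$, then $G(U;W)$ would be very negative.

On the other hand, Gaussian integration by parts turns the signed weights into a Taylor expansion of the functional along the line from $g$ to $g+ty$, where $y\in X$ is random. This displacement is long. However, it only multiplies the weight of $x$ by about $\exp(t^2\ip xy)$, which is close to $1$. So $U$ moves little in its own seminorm, even for complex displacements. Since $h$ has no zeros with real part inside $\Lambda$, the Taylor expansion is accurate, and its value is almost nonnegative.

Comparing the two estimates shows that the defect of $W$ is a fixed fraction of $\tau$. For $\tau$ we use a smoothed defect of the same average at a slightly larger value of $t$. Thus each small decrease of $t$ reduces the defect by a constant factor, and we iterate. A recursion of similar shape, which spends a little noise at each step to shrink a remainder, is used in \cite{KL} to factor matrix-valued functions.

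The volume bounds then follow by a covering argument. For forms, the required bound on $\theta$ is an instance of \eqref{hyper}.

\section{Signed Averages in a Hyperbolicity Cone}

In this section $X$ is a finite set of unit vectors in $\R^D$ with a probability measure. We let $x,y$ be independent samples from it, independent of $g$. Let $\Lambda\subseteq E$ be the cone of a hyperbolic polynomial of degree $m$. We fix an integer $p\ge4\log(8m)$ and a number $\theta>0$ such that
\begin{equation}\label{overlap}
\E_x\ip xy^{4p}\le\theta^{4p}\qquad\text{for every }y\in X.
\end{equation}
For a map $b:X\to E$ define
\[
L_t(g,x)=\sum_{j=0}^{2p}\frac{t^j}{j!}H_j(\ip gx),\qquad
W_t[b](g)=\E_x\,L_t(g,x)\,b(x).
\]

\begin{theorem}\label{positivity}
There is an absolute constant $0<c_0\le1/4$ with the following property. Let $e\in\Lambda$, and suppose $0\preceq b(x)\preceq e$ for all $x\in X$. Define $\delta$ by \eqref{defect}. Then
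\[
\|\delta(W_t[b])\|_p\le3\cdot4^{-p}\qquad\text{for }0\le t\le c_0(p\theta)^{-1/2}.
\]
\end{theorem}

\subsection{Reduction to a Single Step}
We may assume that $e$ is interior. Otherwise we replace it by $e+\eta e_0$ with $e_0$ interior. Since $\Lambda$ is closed, the corresponding defects increase to $\delta$ as $\eta\downarrow0$, and monotone convergence applies. From now on eigenvalues are taken with respect to $e$.

Let $\gamma\le1/2$ be a small absolute constant, to be fixed below, and put $t_0=\gamma(p\theta)^{-1/2}$. Write
\[
W_t[b]=\sum_{j=0}^{2p}t^jF_j[b],\qquad F_j[b]=\frac1{j!}\,\E_x\,H_j(\ip gx)\,b(x).
\]
For any $b:X\to E$ and $j\le2p$, formula \eqref{orth}, the Cauchy--Schwarz inequality and \eqref{overlap} give
\[
\E|F_j[b]|^2\le\E\,|\ip xy|^j\,|b(x)|\,|b(y)|\le\theta^j\,\E|b|^2.
\]
By \eqref{hyper} we obtain
\begin{equation}\label{terms}
\big\|\,t^j|F_j[b]|\,\big\|_p\le\gamma^j(\E|b|^2)^{1/2}\qquad(0\le t\le t_0).
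\end{equation}

Call $b$ \emph{admissible} if $0\preceq b\preceq e$. In that case $|b|\le\sqrt m$. Put
\[
N(t)=\sup\{\|\delta(W_t[b])\|_p\mid b\text{ admissible}\}.
\]
Then $N(t_0)\le2\sqrt m$ by \eqref{terms}. Since $W_{\rho t}[b]=T_\rho W_t[b]$ and $\delta$ is convex, $N$ is nondecreasing.

\begin{lemma}\label{step}
Let $\rho=(1-1/p)^{1/2}$. If $\gamma$ is small enough, then
\[
N(\rho t)\le\tfrac23\big(N(t)+4^{-p}\big)\qquad\text{for }0<t\le t_0.
\]
\end{lemma}

Apply this lemma $4p$ times. Since $2\sqrt m\le\exp(p/8)$, we get
\[
N(\rho^{4p}t_0)\le(2/3)^{4p}\,2\sqrt m+2\cdot4^{-p}\le3\cdot4^{-p}.
\]
As $\rho^{4p}\ge1/16$, Theorem \ref{positivity} follows with $c_0=\gamma/16$.

It remains to prove Lemma \ref{step}. Fix $t$ and an admissible $b$, and set
\begin{gather*}
s=\rho t,\qquad \nu=N(t)+4^{-p},\qquad \phi=\delta(W_t[b])+4^{-p},\\
W=W_s[b],\qquad \tau=2T_\rho\phi,\qquad U=W+\tau e.
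\end{gather*}
Then $\|\phi\|_p\le\nu$. By convexity of $\delta$, we have at every point $g$
\begin{equation}\label{inside}
\delta(W)\le\tau/2,\qquad U\succeq(\tau/2)\,e,\qquad \tau\ge2\cdot4^{-p}.
\end{equation}
Also $\|\tau\|_p\le2\nu$.

\subsection{Slow Variation}
For $1\le i\le p$ define the following functions of $(g,y)$, where derivatives are taken in $g$:
\[
\kappa_i=\Big(\frac{s^i}{i!}\|\partial_y^iW\|_U\Big)^{1/i},\qquad
\kappa_i'=\Big(\frac{s^i}{i!}\,\frac{2|\partial_y^i\tau|}{\tau}\Big)^{1/i}.
\]
Let $\kappa=\max_i(\kappa_i+\kappa_i')$. Since $\|e\|_U\le2/\tau$, we have
\begin{equation}\label{jets}
\frac{s^i}{i!}\|\partial_y^iU\|_U\le\kappa^i,\qquad
\frac{s^i}{i!}|\partial_y^i\tau|\le\kappa^i\tau\qquad(1\le i\le p).
\end{equation}

\begin{lemma}\label{slow}
If $\gamma$ is small enough, then $\|\tau\kappa\|_p\le24\gamma\nu$, the norm being taken over $(g,y)$.
\end{lemma}

\begin{proof}
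We first bound $\kappa_i$ for fixed $y$. Let $\zeta(x)=\gamma\ip xy/\theta$, and split it as $\zeta=\zeta_0+\zeta_1$ with $\zeta_0=\zeta\,\mathbf 1_{|\zeta|\le1}$. By \eqref{overlap},
\[
\E_x\zeta_1^{2i}\le\E_x\zeta^{2p}\le\gamma^{2p}.
\]
We have $\partial_yF_j[b]=F_{j-1}[\ip{\cdot}{y}b]$ and $\zeta^i=\zeta_0^i+\zeta_1^i$. Therefore
\[
s^i\partial_y^iW=(s^2\theta/\gamma)^i\,\big(W_s[\zeta_0^ib]+V\big),
\]
where
\[
V=\sum_{j\le2p-i}s^jF_j[\zeta_1^ib]-\sum_{2p-i<j\le2p}s^jF_j[\zeta_0^ib].
\]
Here $s^2\theta/\gamma\le\gamma$. By \eqref{terms} and $m\le2^p$, the $L^p$ norm of $|V|$ is at most $4\sqrt m\,\gamma^p\le4^{-p}\le\nu$ for small $\gamma$.

The maps $b^\pm=\frac12(1\pm\zeta_0^i)b$ are admissible. Hence $\delta^\pm=\delta(W_s[b^\pm])$ satisfy $\|\delta^\pm\|_p\le N(s)\le\nu$. Furthermore
\[
W\pm W_s[\zeta_0^ib]=2W_s[b^\pm]\succeq-2\delta^\pm e.
\]
Since $W\preceq U$ and $e\preceq2U/\tau$, this gives
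\[
\|W_s[\zeta_0^ib]\|_U\le1+4(\delta^++\delta^-)/\tau.
\]
Put $S=\tau+4\delta^++4\delta^-+2|V|$. We have shown that $\kappa_i^i\le\gamma^iS/\tau$. As $S\ge\tau$, it follows that $\tau\kappa_i\le\gamma S$, and so
\[
\|\tau\kappa_i\|_p\le12\gamma\nu.
\]

Next we bound $\kappa_i'$ for fixed $g$. Let $J=\nabla^i\tau(g)$ and $l=\lceil p/i\rceil$. Then $2li\le4p$, and
\[
\E_y\ip J{y^{\otimes i}}^{2l}\le|J|^{2l}\,\big|\E\,y^{\otimes2li}\big|
=|J|^{2l}\big(\E\ip xy^{2li}\big)^{1/2}\le|J|^{2l}\theta^{li}.
\]
Since $2li\ge p$, the $L^p$ norm over $y$ of $|\partial_y^i\tau|^{1/i}$ is at most $|J|^{1/i}\theta^{1/2}$.

Let $\tau_2=2(T_\rho\phi^2)^{1/2}$, so that $\tau_2\ge\tau$ and $\|\tau_2\|_p\le2\nu$. By \eqref{smooth}, $|J|\le p^{i/2}\sqrt{i!}\,\tau_2$. Thus the $L^p$ norm of $\kappa_i'$ over $y$ is at most
\[
s\sqrt{p\theta}\,(2\tau_2/\tau)^{1/i}\le2\gamma\tau_2/\tau.
\]
This gives $\|\tau\kappa_i'\|_p\le4\gamma\nu$. Finally, the maximum over $i$ costs a factor of at most $p^{1/p}\le3/2$.
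\end{proof}

\subsection{Proof of Lemma \ref{step}}
Consider the linear functional
\[
A(g;v)=\tau(g)^{2p}\,G(U(g);v),\qquad v\in E.
\]
We estimate $\E A(g;W)$ from below and from above.

By \eqref{inside}, $|h(U)|$ is bounded away from zero. So $A$ is smooth in $g$, and it and its derivatives have polynomial growth. Formula \eqref{parts} gives
\begin{equation}\label{taylor}
\E\,A\Big(g;\sum_{j\le p-2}s^jF_j[b]\Big)=\E_{g,y}\sum_{j\le p-2}\psi_j,
\qquad \psi_j=\frac{s^j}{j!}\,\partial_y^jA(g;b(y)).
\end{equation}

Fix $(g,y)$. Let $\hat U(z)$ and $\hat\tau(z)$ be the Taylor polynomials of degree $p$ of $U(g+zsy)$ and $\tau(g+zsy)$ at $z=0$, and put
\[
\psi(z)=\hat\tau(z)^{2p}\,G(\hat U(z);b(y)).
\]
By the chain rule, $\psi_j$ is the $j$th Taylor coefficient of $\psi$ for $j\le p-2$. For complex $z$ with $|z|\le a:=1/(3\kappa)$, the bounds \eqref{jets} give
\[
\operatorname{Re}\hat U(z)\succeq U/2\succeq(\tau/4)\,e,\qquad |\hat\tau(z)|\le2\tau.
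\]
By Lemma \ref{gradient}, $\psi$ is holomorphic on this disc, nonnegative on its real diameter, and bounded in modulus by
\[
\Psi=(2\tau)^{2p}\,m\,(8/\tau)^{p+1}=8m\,32^p\tau^{p-1}.
\]
We claim that
\begin{equation}\label{partial}
\sum_{j\le p-2}\psi_j\ge-2\Psi\,(2/a)^{p-1}=-16m\,32^p(6\tau\kappa)^{p-1}.
\end{equation}
The $j$th Taylor coefficient of $\psi$ has modulus at most $\Psi a^{-j}$. If $a\ge2$, the sum differs from $\psi(1)\ge0$ by at most $2\Psi a^{-(p-1)}$. If $a<2$, the modulus of the sum is at most
\[
\Psi\sum_{j\le p-2}2^{-j}(2/a)^j\le2\Psi\,(2/a)^{p-1}.
\]
If $\kappa=0$, then $\psi$ is a nonnegative constant. This proves \eqref{partial}. By Lemma \ref{slow}, the expectation \eqref{taylor} is at least $-16m\,32^p(144\gamma\nu)^{p-1}$.

For the remaining terms of $W$, Lemma \ref{gradient} and \eqref{inside} give $|A(g;v)|\le m4^{p+1}\tau^{p-1}|v|$. By H\"older's inequality and \eqref{terms},
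\[
\Big|\E\,A\Big(g;\sum_{j=p-1}^{2p}s^jF_j[b]\Big)\Big|
\le m\,4^{p+1}(2\nu)^{p-1}\cdot2\sqrt m\,\gamma^{p-1}.
\]
Since $m\le2^p$, each of the two errors is at most $(c\gamma\nu)^{p-1}$ for an absolute constant $c$. We fix $\gamma$ so small that $c\gamma\le1/16$. Then $(c\gamma)^{p-1}\le4^{-p}\le\nu$, and
\begin{equation}\label{below}
\E\,A(g;W)\ge-2\nu^p.
\end{equation}

For the upper estimate, let $\tau\mu_1\le\dots\le\tau\mu_m$ be the eigenvalues of $U$. Since $W=U-\tau e$, Lemma \ref{gradient} gives
\[
A(g;W)=\tau^p\sum_i(\mu_i-1)\mu_i^{-p-1}.
\]
Every summand is at most $1$. Suppose $\delta(W)=\epsilon\tau>0$. Then $\epsilon\le1/2$ and $\mu_1=1-\epsilon$. Since $(1-\epsilon)^{-1}\ge\max(1,4\epsilon)$, the first summand is at most $-\epsilon(4\epsilon)^{p-1}=-(4\epsilon)^p/4$. In all cases, therefore,
\[
A(g;W)\le m\tau^p-\tfrac14\big(4\delta(W)\big)^p.
\]
Taking expectations and using \eqref{below}, we obtain
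\[
\tfrac14\,4^p\,\|\delta(W)\|_p^p\le m(2\nu)^p+2\nu^p\le2m(2\nu)^p.
\]
Hence
\[
\|\delta(W)\|_p\le\tfrac12(8m)^{1/p}\nu\le\tfrac12\exp(1/4)\,\nu\le\tfrac23\,\nu.
\]
This proves Lemma \ref{step}, and with it Theorem \ref{positivity}.\qed

\section{Hyperbolic Shadows}

We now prove Theorem \ref{general}. Note that $D^{-1/2}\le\theta\le1$, and put $t=c_0w$. We take $\alpha$ large enough for each inequality below that involves $p$.

\begin{lemma}\label{point}
There are a vector $u\in\R^D$ and a number $\omega\ge1$, both functions of $g$, such that $tu/(D\omega)\in Q$ almost surely and
\[
\E\,\omega\le4,\qquad \E|u-g|^2\le D/p,\qquad |\E u|\le1/t.
\]
\end{lemma}

\begin{proof}
By Carath\'eodory's theorem, some finitely supported probability measure on $X$ has the same moments as $x$ up to degree $4p$. We use this measure, so that Section 5 applies.

Write $Q=\pi(\Lambda\cap\mathcal A)$ and choose $b(x)\in\Lambda\cap\mathcal A$ with $\pi(b(x))=x$. Let $\bar b$ be given by Lemma \ref{center}. Then $\bar b\in\Lambda\cap\mathcal A$ and $|\pi(\bar b)|\le1$. Theorem \ref{positivity} with $e=m\bar b$ gives a random variable $\eta\ge0$ such that, almost surely,
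\[
W_t[b]+\eta\bar b\in\Lambda,\qquad\text{and}\qquad \|\eta\|_2\le3m4^{-p}.
\]
Put $z=\E_xL_t(g,x)$, $v=\E_xL_t(g,x)x$ and $\omega=1+|z|+\eta$. The point
\[
\omega^{-1}\Big(W_t[b]+\eta\bar b+(1+|z|-z)\,\E b\Big)
\]
lies in $\Lambda$ and is an affine combination of points of $\mathcal A$. Its image under $\pi$ is $(v+\eta\pi(\bar b))/\omega$, because $\E x=0$. So we set
\[
u=\frac Dt\big(v+\eta\,\pi(\bar b)\big).
\]

By \eqref{orth}, $\E z^2\le\exp(t^2\theta)\le4$, and hence $\E\omega\le4$. Since $\E v=0$, we have $|\E u|\le3mD4^{-p}/t\le1/t$.

The term of degree one in $v$ is $tg/D$, so
\[
\E|v-tg/D|^2=\sum_{j=2}^{2p}\frac{t^{2j}}{j!}\,\E\ip xy^{j+1}.
\]
We have $\E\ip xy^2=1/D$. Splitting according to whether $|\ip xy|\le2\theta$, we get
\[
\E|\ip xy|^{j+1}\le\frac{(2\theta)^{j-1}}{D}+(2\theta)^{j+1}2^{-4p}\le\frac{2(2\theta)^{j-1}}{D}.
\]
As $t^2\theta=c_0^2/p$, the sum is at most $4c_0^2t^2/(pD)$. Using $1/t\le\sqrt p/c_0$, we conclude that
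\[
\big(\E|u-g|^2\big)^{1/2}\le2c_0\sqrt{D/p}+3mD4^{-p}/t\le\sqrt{D/p}.\qedhere
\]
\end{proof}

\subsection{Proof of the Upper Bound}
Let $K=Q^\circ$. For $f\in K$,
\[
0\le\E\,(1-\ip fx)(|f|+\ip fx)=|f|-|f|^2/D,
\]
so $K$ lies in the ball of radius $D$.

Fix $f_0\in K$ and $a>0$. Every $f\in K$ satisfies $\ip fu\le D\omega/t$. Writing $g=u+(g-u)$, we get from Lemma \ref{point}
\[
\E\sup_{f\in K,\ |f-f_0|\le a}\ip{f-f_0}{g}\le\frac{5D}{t}+a\sqrt{D/p}.
\]
Let $a_i=2^i\sqrt D/t$. By Sudakov's inequality, the part of $K$ within distance $a_i$ of $f_0$ is covered by at most
\[
\exp\big(cD(4^{-i}+1/p)\big)
\]
balls of radius $a_{i-1}$ with centers in $K$.

Since $t\le D^{1/4}$, we have $a_p\ge2^p\ge D$. Start from the ball of radius $a_p$ about the origin and apply the covering bound for $i=p,\dots,1$. This covers $K$ by $\exp(cD)$ balls of radius $a_0$. Therefore
\[
\vrad Q^\circ\le c\sqrt D/t.
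\]
The constant here does not depend on $\alpha$, so this is the first bound of Theorem \ref{general}.

\subsection{Proof of the Lower Bounds}
Since $Q^\circ$ is bounded, the origin is interior to $Q$. If $Q$ is unbounded, its volume is infinite. Otherwise the bound on $\vrad Q$ follows from the Bourgain--Milman inequality applied to the closure of $Q$.

For the last claim we may assume that $D$ is large, since for bounded $D$ and small $\beta$ it is vacuous. By Lemma \ref{point} and Markov's inequality, with probability more than $1/2$ we have
\[
\omega\le40,\qquad |u-g|\le\sqrt D/4,\qquad \sqrt D/2\le|g|\le2\sqrt D.
\]
In that case $y=tu/(40D)$ lies in $Q$, and $|y|\le t/\sqrt D$ and $\ip gy\ge t/320$. Thus the function
\[
g\mapsto\sup\{\ip gy\mid y\in Q,\ |y|\le t/\sqrt D\}
\]
has median at least $t/320$. It is $(t/\sqrt D)$-Lipschitz. By Gaussian concentration it is at least $t/640$ with probability at least $1-\exp(-cD)$. This completes the proof of Theorem \ref{general}. We may and do assume $\beta\le1/2$.

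\section{Nonnegative Polynomials}

Theorem \ref{main} follows from the next statement, whose constants do not depend on $n$ or $k$.

\begin{theorem}\label{full}
Let $R$ be a hyperbolic relaxation of degree $m$. Put
\[
p=\lceil\alpha\log(2mD_M)\rceil,\qquad w_0=D_M^{1/4}(4p)^{-(k+1)/2}.
\]
Then
\[
\vrad\widetilde K(R)\le\alpha/w_0,\qquad \vrad R\ge\beta w_0.
\]
Moreover, $\inf_{y\in R}\ip fy\le-\beta w_0/2$ for all $f$ in the unit sphere of $M$ outside a set of normalized measure $3\exp(-\beta D_M)$.
\end{theorem}

The average of $\max_{\sph}|f|$ over the unit sphere of $M$ is at most $2\sqrt{2n(2k+1)}$ \cite[Theorem 5.2]{Bl}. So for fixed $k\ge2$ and $m=\exp(n^{o(1)})$, the relaxation misses the minimum of a typical form by a factor of at least $n^{(k-1)/2-o(1)}$.

\subsection{Proof of the Upper Bound}
Let $v$ be uniform on $\sph$ and put $x=q_v/\sqrt{D_M}$. For $f\in M$ we have $\E\ip f{q_v}=0$ and $\E\ip f{q_v}^2=\ip ff$. Hence $x$ has mean zero and covariance $I/D_M$. Its length is constant by rotation invariance, and so equals $1$.

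For a unit vector $y\in M$, the function $\ip xy$ is a form of degree $2k$ in $v$ with $L^2$ norm $D_M^{-1/2}$. By \eqref{hyper},
\[
\theta\le(4p)^kD_M^{-1/2},\qquad\text{and therefore}\qquad w\ge w_0.
\]
Apply Theorem \ref{general} to $Q=R/\sqrt{D_M}$. Since $\widetilde K(R)=-Q^\circ/\sqrt{D_M}$, both volume bounds follow. For the last claim take $f=-g/|g|$, and use that $|g|\le2\sqrt{D_M}$ with probability at least $1-\exp(-D_M/2)$. This proves Theorem \ref{full}.

For fixed $k$ the dimension $D_M$ has order $n^{2k}$, so the first part of Theorem \ref{main} follows.

For the second part, let $K=\pi(\Lambda\cap\mathcal A)\subseteq\widetilde C$ have positive volume, where $\Lambda$ is the cone of positive semidefinite $m\times m$ matrices. By restricting to the range of a feasible matrix of maximal rank, we may assume that $\mathcal A$ contains a positive definite matrix. Let $R$ be the set of $y\in M$ for which there exist $Y\in\Lambda$ and $s\ge0$ with
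\[
1+\ip{\pi(Z)}{y}=\tr(ZY)+s\qquad\text{for all }Z\in\mathcal A.
\]
These conditions are affine in $(y,Y,s)$. So $R$ is a hyperbolic shadow for the polynomial $s\det Y$, which has degree at most $m+1$. Clearly $K\subseteq\widetilde K(R)$.

The affine function $1+\pi(Z)(v)$ is nonnegative on $\Lambda\cap\mathcal A$, and this set is strictly feasible. Semidefinite duality therefore gives $q_v\in R$. Thus $R$ is a hyperbolic relaxation, and the first part applies.

\subsection{Proof of the Lower Bound}
We prove Theorem \ref{converse} with
\[
K_\ell=\{f\in M\mid r^{2\ell-2k}(f+r^{2k})\text{ is a sum of squares}\}.
\]
This is a spectrahedral shadow of size $m=N_\ell$, where $N_j=\binom{n+j-1}{j}$.

Let $\Gamma$ be a matrix on $(\R^n)^{\otimes k}$ with independent standard Gaussian entries. Let $\Pi$ be the orthogonal projection of $(\R^n)^{\otimes\ell}$ onto the symmetric tensors. Put
\[
f(v)=\ip{\Gamma v^{\otimes k}}{v^{\otimes k}},\qquad \Gamma_\ell=\Pi(\Gamma\otimes I)\Pi.
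\]
Then $r^{2\ell-2k}f=\ip{\Gamma_\ell v^{\otimes\ell}}{v^{\otimes\ell}}$.

By Schur's lemma for $GL_n$, the partial trace of $\Pi$ over the first $k$ factors is $N_\ell/N_{\ell-k}$ times the projection onto symmetric tensors of order $\ell-k$. Hence
\[
\E\,\Gamma_\ell\Gamma_\ell^T=\E\,\Gamma_\ell^T\Gamma_\ell=\frac{N_\ell}{N_{\ell-k}}\,\Pi,
\qquad \frac{N_\ell}{N_{\ell-k}}\le\Big(\frac{2kn}{\ell}\Big)^k.
\]
A centered Gaussian $m\times m$ matrix $Z$ with $\|\E ZZ^T\|,\|\E Z^TZ\|\le b$ satisfies $\E\|Z\|\le\sqrt{2b\log2m}$ \cite[Theorem 4.1.1]{Tr}. So with probability at least $1/2$,
\[
\|\Gamma_\ell\|\le a:=2\sqrt{2(2kn/\ell)^k\log2m}.
\]
In that case $|\int f\,d\sigma|\le a$. The symmetric part of $\Gamma_\ell+(2a-\int f\,d\sigma)\Pi$ is then positive semidefinite. This means that the projection $f_0$ of $f$ to $M$ lies in $2aK_\ell$.

It remains to bound the density of $f_0$. The coordinates of $f$ in the basis $\binom{2k}{\mu}^{1/2}v^\mu$ are independent standard Gaussians. Suppose a form $\phi$ has coordinate vector $z$ in this basis, and let $\xi$ be standard Gaussian in $\R^n$. The top Hermite component of $\phi$ gives $\E\phi(\xi)^2\ge(2k)!\,|z|^2$. Since $\E|\xi|^{4k}\le(n+4k)^{2k}$, it follows that
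\[
\int\phi^2\,d\sigma\ge(n+4k)^{-2k}|z|^2.
\]
Thus the covariance of $f$, and hence that of $f_0$, is at least $(n+4k)^{-2k}I$. Bounding the Gaussian density by its maximum, we get
\[
\operatorname{Vol}(2aK_\ell)\ge\tfrac12\,(2\pi)^{D_M/2}(n+4k)^{-kD_M}.
\]
The unit ball of $M$ has volume at most $(c/D_M)^{D_M/2}$. Therefore
\[
\vrad K_\ell\ge\frac{c\sqrt{D_M}}{a\,(n+4k)^k},
\]
which is the bound of Theorem \ref{converse}.

\section{Tensors and Separable States}

We close with two further applications of Theorem \ref{general}.

\subsection{Random Tensors}
Fix $d\ge3$, and let $g\in(\R^n)^{\otimes d}$ have independent standard Gaussian entries. The maximum of $\ip g{v_1\otimes\dots\otimes v_d}$ over unit vectors is typically of order $\sqrt n$. Bounding it from above is the certification problem of tensor principal component analysis. Sums of squares certify $n^{d/4}$ up to logarithmic factors \cite{BGL}. No hyperbolic relaxation of degree $\exp(n^{o(1)})$ improves this exponent, even if the vectors are restricted to the discrete cube.

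\begin{theorem}
Let $Q$ be a hyperbolic shadow of degree $m$ that contains $v_1\otimes\dots\otimes v_d$ for all $v_i\in\{\pm n^{-1/2}\}^n$. With probability at least $1-2\exp(-\beta n^d)$,
\[
\sup_{y\in Q}\ip gy\ge\beta_2\,n^{d/4}(\log mn)^{-(d+2)/4},
\]
where $\beta_2>0$ depends only on $d$.
\end{theorem}

\begin{proof}
Choose the $v_i$ independently and uniformly. Their tensor product is a unit vector with mean zero and covariance $I/n^d$. Khintchine's inequality gives $\theta\le(4p/n)^{d/2}$. Now apply Theorem \ref{general} with $p=\lceil\alpha\log(2mn^d)\rceil$.
\end{proof}

\subsection{Separable States}
A state on $\mathbb C^n\otimes\mathbb C^n$ is a positive semidefinite Hermitian matrix of trace one. It is \emph{separable} if it is a convex combination of matrices $\xi\xi^*\otimes\eta\eta^*$ with $|\xi|=|\eta|=1$. In the Hilbert--Schmidt metric, the set of all states has volume radius of order $n^{-1}$, and the set of separable states has volume radius of order $n^{-3/2}$ \cite{AS}. A relaxation of polynomial degree recovers at most a power of $\log n$ out of this factor $\sqrt n$.

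\begin{theorem}
Let $Q$ be a hyperbolic shadow of degree $m$ in the space of Hermitian matrices of trace one. If $Q$ contains all separable states, then
\[
\vrad Q\ge\beta_3\,n^{-1}(\log mn)^{-3/2},
\]
where $\beta_3>0$ is an absolute constant.
\end{theorem}

\begin{proof}
Translate by $-I/n^2$ to the space of traceless matrices, which has dimension $D=n^4-1$. Let $z=\xi\xi^*\otimes\eta\eta^*-I/n^2$, with $\xi,\eta$ independent uniform unit vectors. Then $\E z=0$. For Hermitian $Y$,
\[
\E(\xi^*Y\xi)^2=\frac{\tr Y^2+(\tr Y)^2}{n(n+1)}.
\]
So the covariance $\Sigma$ of $z$ is at least $(n(n+1))^{-2}$ times the identity. Hence $S=(D\Sigma)^{-1/2}$ has norm at most $2$.

The vector $x=Sz$ has covariance $I/D$. Its length is constant by invariance under $U(n)\times U(n)$, and so equals $1$. A linear function of $x$ is a real form of degree two in each of $\xi$ and $\eta$. Thus $\theta\le(4p)^2D^{-1/2}$ by \eqref{hyper}. Theorem \ref{general} with $p=\lceil\alpha\log(2mD)\rceil$ gives
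\[
2\vrad Q\ge\vrad(SQ)\ge\beta D^{-1/4}(4p)^{-3/2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} G. Aubrun, S. Szarek, \textit{Tensor products of convex sets and the volume of separable states on $N$ qudits.} Phys. Rev. A 73 (2006), 022109.

\bibitem{BHK} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin, \textit{A nearly tight sum-of-squares lower bound for the planted clique problem.} SIAM J. Comput. 48 (2019), 687--735.

\bibitem{BV} A. Barvinok, E. Veomett, \textit{The computational complexity of convex bodies.} Contemp. Math. 453 (2008), 117--137.

\bibitem{BGLS} H. Bauschke, O. G\"uler, A. Lewis, H. Sendov, \textit{Hyperbolic polynomials and convex analysis.} Canad. J. Math. 53 (2001), 470--488.

\bibitem{BGL} V. Bhattiprolu, V. Guruswami, E. Lee, \textit{Sum-of-squares certificates for maxima of random tensors on the sphere.} APPROX/RANDOM 2017.

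\bibitem{Bl} G. Blekherman, \textit{Volumes of nonnegative polynomials, sums of squares and powers of linear forms.} arXiv preprint (2004).

\bibitem{BM} J. Bourgain, V. Milman, \textit{New volume ratio properties for convex symmetric bodies in $\R^n$.} Invent. Math. 88 (1987), 319--340.

\bibitem{BDP} J. Bri\"et, D. Dadush, S. Pokutta, \textit{On the existence of 0/1 polytopes with high semidefinite extension complexity.} Math. Program. 153 (2015), 179--199.

\bibitem{BR} J. Brown-Cohen, P. Raghavendra, \textit{Extended formulation lower bounds for refuting random CSPs.} arXiv:1911.02911.

\bibitem{Fa} H. Fawzi, \textit{On polyhedral approximations of the positive semidefinite cone.} arXiv:1811.09649.

\bibitem{Ga} L. G\aa rding, \textit{An inequality for hyperbolic polynomials.} J. Math. Mech. 8 (1959), 957--965.

\bibitem{GHR} S. Gharibian, C. Hecht, D. Rudolph, \textit{Semidefinite extension complexity of the separable set, with applications to approximate disentanglers.} arXiv:2609.09033.

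\bibitem{Gh} M. Ghosh, \textit{Random harmonics and LP integrality gaps for polynomial optimization on the sphere.} arXiv:2611.08836.

\bibitem{Gu} O. G\"uler, \textit{Hyperbolic polynomials and interior point methods for convex programming.} Math. Oper. Res. 22 (1997), 350--377.

\bibitem{HKP} S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer, \textit{The power of sum-of-squares for detecting hidden structures.} FOCS 2017.

\bibitem{Ja} S. Janson, \textit{Gaussian Hilbert Spaces.} Cambridge University Press, 1997.

\bibitem{KL} P. Kothari, A. Lin, \textit{Exponential lower bounds on semidefinite programming relaxations for CSPs.} arXiv:2612.02300.

\bibitem{KPV} M. Kummer, D. Plaumann, C. Vinzant, \textit{Hyperbolic polynomials, interlacers, and sums of squares.} arXiv:1212.6696.

\bibitem{KWB} D. Kunisky, A. Wein, A. Bandeira, \textit{Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio.} arXiv:1907.11636.

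\bibitem{LT} M. Ledoux, M. Talagrand, \textit{Probability in Banach Spaces.} Springer, 1991.

\bibitem{LRS} J. Lee, P. Raghavendra, D. Steurer, \textit{Lower bounds on the size of semidefinite programming relaxations.} STOC 2015.

\bibitem{OA} OpenAI, \textit{Hyperbolicity cones without semidefinite lifts.} Preprint (2026), github.com/openai/math.

\bibitem{RRSW} P. Raghavendra, N. Ryder, N. Srivastava, B. Weitz, \textit{Exponential lower bounds on spectrahedral representations of hyperbolicity cones.} arXiv:1711.11497.

\bibitem{Sa1} J. Saunderson, \textit{Limitations on the expressive power of convex cones without long chains of faces.} arXiv:1902.06401.

\bibitem{Sa2} J. Saunderson, \textit{Certifying polynomial nonnegativity via hyperbolic optimization.} arXiv:1904.00491.

\bibitem{Tr} J. Tropp, \textit{An introduction to matrix concentration inequalities.} Found. Trends Mach. Learn. 8 (2015), 1--230.

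\bibitem{WEM} A. Wein, A. El Alaoui, C. Moore, \textit{The Kikuchi hierarchy and tensor PCA.} FOCS 2019.

\end{thebibliography}
\end{document}
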